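# The Burke property implies KPZ universality for planar lattice polymers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every planar lattice polymer or last passage model with the Burke property converges to the directed landscape, under mild regularity conditions and the usual condition of nonzero curvature. In particular its free energy has GUE Tracy–Widom fluctuations. The weight law is fixed, and no exact formula for the model is used. We also construct infinite-dimensional families of such models, at positive and at zero temperature. The main tool is a uniqueness theorem for the inviscid KPZ equation on Wiener space.

## 1. Introduction

### Setting and results

Let $x\oplus y$ mean either $\log(e^x+e^y)$ (polymer) or $\max(x,y)$ (last passage percolation, LPP). Attach to each site of $\mathbb Z^2$ an independent copy of a real random pair $(U,V)$, the weights of the horizontal and vertical edges entering that site. We relabel the site $(j,k-j)$ as $(j,k)$ and call $k$ time. The free energy $L(i,r;j,k)$ is the $\oplus$-sum of the total weights of all up-right paths from $(i,r)$ to $(j,k)$.

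The model has the *Burke property* if:

**(B)** There is a real random variable $X$, independent of $(U,V)$, such that $I=U\oplus(V+X)$ and $J=I-X$ are independent.

For polymers this is the invariance property of Chaumont and Noack [CN1], with $(R^1,R^2)=(e^I,e^J)$, but without their assumption that $V$ is a function of $U$. Put

$$\sigma^2=\operatorname{Var}X,\qquad p=\frac{\operatorname{Var}J}{\sigma^2},\qquad \gamma=p\,E(I-EI)^3+(1-p)\,E(J-EJ)^3 .$$

We also assume:

**(R1)** $U,V$ are integrable, and $|I|,|J|$ have some finite exponential moment.

**(R2)** $X$ has a density $\rho$, and $\int E[X-EX;\,X>x]^2\rho(x)^{-1}dx<\infty$ (with $0/0=0$).

**(R3)** $\gamma>0$.

Condition (R2) says that the Stein kernel of $X$ is square integrable. It holds, for example, for log-concave densities. Condition (R3) says that the growth speed has positive curvature as a function of the slope.

**Theorem A.** *Assume (B) and (R1)–(R3). Let $T=\sigma^3N^{3/2}/(\sqrt2\,\gamma)$, and let $\bar L$ be the free energy for the weights $(U-EI,V-EJ)$. As $N\to\infty$,*

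$$\frac{\sqrt2}{\sigma\sqrt N}\,\bar L\big(\lfloor pTs+Nx\rfloor,\lfloor Ts\rfloor;\lfloor pTt+Ny\rfloor,\lfloor Tt\rfloor\big)\ \Longrightarrow\ \mathcal L(x,s;y,t)$$

*in finite-dimensional distributions on $\{s<t\}$, where $\mathcal L$ is the directed landscape. In particular, $\bar L(0,0;\lfloor pn\rfloor,n)/(\gamma n/2)^{1/3}$ converges to the GUE Tracy–Widom law.*

Chaumont and Noack showed that, under regularity assumptions, only four families of polymers satisfy (B) when $V$ is a function of $U$. Without that restriction the class is infinite-dimensional.

**Theorem B.** *Fix $\mu\in(0,1)$. There is $\varepsilon>0$ with the following property. Suppose that either*

1. *$\oplus=\max$, $\vartheta=1$, and $\omega$ is any function with $\|\omega-1\|_{C^2[0,\infty)}\le\varepsilon$; or*
2. *$\oplus$ is the polymer sum, $\vartheta=2$, and $\omega(a)=1+\int_{[0,1/8]}e^{-\eta a}m(d\eta)$ for any signed measure $m$ of total variation at most $\varepsilon$.*

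*Then there is a law of $(U,V)$ under which $e^{-U/\vartheta}$ has density proportional to $a^{\mu-1}e^{-a}\omega(a)$, and to which Theorem A applies in every direction $p\in(0,1)$.*

*Theorem A also applies to the log-gamma, strict-weak, beta and inverse-beta polymers, for all parameter values of their stationary versions in [CN1].*

### Previous results

For a fixed weight law, Tracy–Widom limits were known through exact formulas. This covers exponential and geometric LPP [J], the log-gamma polymer [BCR, BCD], and, in various parameter ranges, the strict-weak and beta polymers [CSS, OO, BC]. For the inverse-beta polymer there is a replica derivation [TL].

The directed landscape was constructed in [DOV]. It is known to be the limit of the classical LPP models [DV] and of the log-gamma polymer [Z].

Product stationarity alone has given fluctuation exponents but not limit laws [S, CN2, LNS]. Limit laws for non-solvable models have required a regime that degenerates with the system size: directions near an axis [BM], vanishing disorder [R], or exclusion processes that perturb TASEP ([QS]; see the account in [DZ]).

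To my knowledge, Theorems A and B give the first Tracy–Widom and directed landscape limits for an infinite-dimensional class of lattice polymers or LPP models with fixed weight law and fixed interior direction. Weight laws without the Burke property, including general i.i.d. vertex weights, are not covered.

### Method

We compare the model with exponential LPP by interpolating between their semigroups, an idea used in [QS]. We first show that both scaling limits solve the same weak form of $\partial_th=2^{-3/2}(\partial_xh)^2$. This is a version of the second-order Boltzmann–Gibbs principle of [GJ], with sup-norm contraction in place of the Dirichlet form.

We then prove uniqueness by a commutator estimate in the spirit of [DL, AF]. At scale $\ell$ the commutator is about $\ell^{-1/2}$ times the probability that two points lie within distance $\ell$: the point of the profile that influences the future, and the point that influences the past. The first is an argmax. By the Burke property, the second is an argmin. Harris's inequality then bounds the probability by $\ell^{1-o(1)}$.

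We use three results about $\mathcal L$.

**(I1)** [DOV] $\mathcal L$ is continuous. The variable $(t-s)^{-1/3}\big(\mathcal L(x,s;y,t)+\frac{(x-y)^2}{t-s}\big)$ is GUE Tracy–Widom. For fixed $y,t$, almost surely $\mathcal L(x,0;y,t)=-x^2/t+O(1+|x|)$.

**(I2)** [DV, Theorem 1.7 and the remark on the choice of direction] Theorem A holds, uniformly on compact sets, for exponential LPP. Here $U=V$ is exponential with mean 1, and $I,J$ are exponential with mean 2. This model satisfies (B) and (R1)–(R3).

**(I3)** [DZ, Theorem 1.3] Let NW be the set of functions that take rational values on a nonempty finite subset of $\mathbb Q$ and equal $-\infty$ elsewhere. For rational $s\le t$, let $K_{s,t}$ be random operators from NW to upper semicontinuous functions. Suppose that:

- each $K_{s,t}f$ has the law of $\max_x(f(x)+\mathcal L(x,s;\cdot,t))$, with $K_{s,s}f=f$;
- operators for disjoint time intervals are independent;
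- the operators commute with adding rational constants;
- $g\le K_{s,r}f$ implies $K_{r,t}g\le K_{s,t}f$.

Then there is a directed landscape for which $K_{s,t}f=\max_x(f(x)+\mathcal L(x,s;\cdot,t))$ almost surely, for all $s<t$ and $f$.

In Sections 2–6 we subtract constants from $U,V,X$ so that $EI=EJ=EX=0$.

## 2. Consequences of the Burke property

Given $h_0$, let $h_k(j)=\bigoplus_i\big(h_0(i)+L(i,0;j,k)\big)$. The evolution $h_0\mapsto h_k$ commutes with adding constants and is a contraction in the sup norm. Call $h_0$ *stationary* if its increments $X_j=h_0(j)-h_0(j-1)$ are i.i.d. copies of $X$, independent of the weights.

**Lemma 1.** *Let $h_0$ be stationary.*

*(a) Each $h_k$ has i.i.d. increments distributed as $X$. For fixed $j$, the variables $h_{k+1}(j)-h_k(j)$, $k\ge0$, are i.i.d. copies of $J$.*

*(b) Modulo a common additive constant, the fields $(h_k(j))$ and $(-h_{n-k}(-j))$, $0\le k\le n$, have the same law.*

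*(c) For small $|\lambda|$, (B) also holds for the law of $X$ tilted by $e^{\lambda X}$. The laws of $I$ and $J$ are then tilted by $e^{\lambda I}$ and $e^{-\lambda J}$.*

*Proof.* Put $I_j=h_1(j)-h_0(j-1)$ and $J_j=h_1(j)-h_0(j)$. By (B) all these variables are independent. The increments of $h_0$ are $I_j-J_j$, and those of $h_1$ are $I_j-J_{j-1}$. Moreover, $J_j$ is independent of the increments of $h_1$ to the left of $j$. Together with later weights, those increments determine all later growth at $j$. This proves (a).

Given the increments of $h_1$, the pairs $(I_j,J_{j-1})$ have the same conditional law as the pairs $(I_j,J_j)$ have given the increments of $h_0$. This is (b) for one step, and the Markov property gives the general case. For (c), use $e^{\lambda X}=e^{\lambda I}e^{-\lambda J}$. ∎

Write $\Lambda_1(\lambda)=\log Ee^{\lambda I}$ and $\Lambda_2(\lambda)=\log Ee^{-\lambda J}$. The tilted model has direction $p_\lambda=\Lambda_2''/(\Lambda_1''+\Lambda_2'')$, whose derivative at $0$ is $-\gamma/\sigma^2\ne0$.

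**Lemma 2 (localization).** *Fix $K$. There are $c,C>0$ such that the following holds for small $|\lambda|$, large $N$, all $k\le KN^{3/2}$ and all $M\ge1$. Let $h_0$ be stationary with tilt $\lambda$ and $h_0(0)=0$. Put $j=\lfloor p_\lambda k\rfloor$ and $m=Eh_k(j)$. With probability at least $1-Ce^{-M/C}$,*

$$\bigoplus_{|i|\ge MN}\big(h_0(i)+L(i,0;j,k)\big)\le m-2cM\sqrt N,\qquad h_k(j)\ge m-cM\sqrt N .$$

*Proof.* The estimates below are uniform under small tilts, so after recentring we take $\lambda=0$ and $m=0$. Couple the tilted increments $X_i^\lambda$ so that they increase in $\lambda$. Let $\epsilon=N^{-1/2}$. For integers $|a|,|b|\le3$, let $h^{a,b}_0$ use tilt $a\epsilon$ for $i\le0$ and tilt $b\epsilon$ for $i>0$. With $R=j\Lambda_1-(k-j)\Lambda_2$, we have the identity of Rains and Emrah–Janjigian–Seppäläinen [EJS]:

$$Ee^{(a-b)\epsilon h_k^{a,b}(j)}=e^{R(a\epsilon)-R(b\epsilon)}\le C. \tag{1}$$

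Indeed, the factor $e^{(a-b)\epsilon h_0(j)}$ changes the tilt of $X_1,\dots,X_j$ to $a\epsilon$. After this change, $h_k(j)-h_0(j)$ is a sum of $k$ independent tilted copies of $J$. The bound holds because $R(0)=R'(0)=0$, $R''(0)=O(1)$ and $R'''=O(k)$.

Each of the following statements holds outside probability $Ce^{-M/C}$. By Chernoff's bound,

$$\sigma^2M/2\le \epsilon\sum_{0<i\le MN}\big(X_i^{(b+1)\epsilon}-X_i^{b\epsilon}\big)\le2\sigma^2M, \tag{2}$$

and likewise on the left of $0$. For $b\in\{0,1\}$, the contribution of $i\ge MN$ to $\epsilon h_k^{a,b}(j)$ is therefore at most $\epsilon h_k^{b+2,b+1}(j)-\sigma^2M/2$. By (1), this is at most $-\sigma^2M/4$. For $a\in\{0,-1\}$, treat $i\le -MN$ in the same way using $h^{a-1,a-2}$. So for both $h^{0,0}$ and $h^{-1,1}$, the scaled contribution of $|i|\ge MN$ is at most $-\sigma^2M/5$.

By (1) again, $\epsilon h_k^{-1,1}(j)\ge-\sigma^2M/10$. Up to $\epsilon\log2$, this value must come from $|i|<MN$. In that range, (2) gives $\epsilon(h_0^{-1,1}-h_0^{0,0})\le2\sigma^2M$. Hence $\epsilon h_k^{0,0}(j)\ge-3\sigma^2M$. Apply this last bound with a small multiple of $M$ in place of $M$. ∎

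**Lemma 3.** $\displaystyle\lim_{A\to\infty}\limsup_{k\to\infty}\sup_{|j-pk|\le k^{2/3}}P\big(L(0,0;j,k)<-Ak^{1/3}\big)=0.$

*Proof.* We steer a path backwards to the origin. Fix $A\ge1$, and put $k_q=\lfloor2^{-q}k\rfloor$ and $M_q=A(q+1)$. Stop at the first index $Q$ with $k_Q\le k^{1/4}$. Starting from $j_0=j$, we choose points $j_q$ that depend only on weights after time $k_q$ and satisfy $|j_q-pk_q|\le2M_qk_q^{2/3}$.

Given $j_q$, put $n=k_q-k_{q+1}$ and $N=n^{2/3}$. Let $j_{q+1}$ maximize $L(i,k_{q+1};j_q,k_q)$ over $|i-pk_{q+1}|\le M_qN+1$.

To bound this maximum, choose $\lambda$ with $p_\lambda n=j_q-pk_{q+1}$. This is possible with $|\lambda|\le CM_qn^{-1/3}=o(1)$. Apply Lemma 2, translated, with an auxiliary $\lambda$-stationary profile at time $k_{q+1}$. Here $m=O(n\lambda^2+1)$. Outside probability $Ce^{-M_q/C}$, the auxiliary profile is at most $C|\lambda|M_qN+M_q\sqrt N$ on the window. Also, a $\oplus$-sum of $n+1$ terms exceeds their maximum by at most $\log(n+1)$. So, outside probability $Ce^{-M_q/C}$,

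$$L(j_{q+1},k_{q+1};j_q,k_q)\ge-CM_q^2k_q^{1/3}.$$

Finally, $0\le j_Q\le k_Q$ for large $k$. A path from $(0,0)$ to $(j_Q,k_Q)$ chosen without looking at its weights has expected absolute weight $O(k^{1/4})$. By superadditivity, $L(0,0;j,k)\ge-CA^2k^{1/3}$ outside probability $Ce^{-A/C}+o(1)$. ∎

## 3. A Boltzmann–Gibbs principle for Lipschitz functions

Let $B$ be a standard two-sided Brownian motion. Let $W_N(x)=h_0(Nx)/(\sigma\sqrt N)$, where $h_0$ is stationary, linearly interpolated, and zero at $0$. Couple these so that $W_N\to B$ locally uniformly almost surely.

A function $f:C(\mathbb R)\to\mathbb C$ has *charge* $\theta$ if $f(h+c)=e^{i\theta c}f(h)$ for constants $c$. Let $\mathcal H_\theta$ be the Hilbert space of such functions, with $\|f\|^2=E|f(B)|^2$. For functions of opposite charges put $\langle f,\varphi\rangle=E f(B)\varphi(B)$.

For a compactly supported real measure $\alpha$ let $e_\alpha(h)=\exp(i\int h\,d\alpha)$. The $e_\alpha$ with $\alpha(\mathbb R)=\theta$ span a dense subspace of $\mathcal H_\theta$. This remains true if $\alpha$ is required to be finitely supported, or to have a smooth density.

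Let $\mathrm{Lip}(M,K)$ be the set of functions of the relevant charge with

$$|f|\le K,\qquad |f(h)-f(\tilde h)|\le K\sup_{[-M,M]}|h-\tilde h|.$$

For $0<\delta\le1$ define the Itô integral

$$Z_\delta(x)=\delta^{-1}\int_0^x\big(B(y)-B(y-\delta)\big)\,dB(y),\qquad EZ_\delta(x)^2=|x|/\delta .$$

Sums and integrals from $0$ to negative $x$ carry a minus sign. For a function $w$ with $Ew(X)=0$, put $w^\sharp(x)=E[w(X);X>x]/\rho(x)$. Write $\tau$ for $w^\sharp$ when $w(x)=x$. Then $\tau\ge0$, $E\tau(X)=\sigma^2$, and $\tau(X)\in L^2$ by (R2).

**Lemma 4.** *Suppose $w(X),w^\sharp(X)\in L^2$ and $Ew(X)=EXw(X)=0$. Let $\Phi_N\in\bigcup_M\mathrm{Lip}(M,1)$ have charge zero, and put*

$$S_N(x)=E\Big[\Phi_N(W_N)\sum_{0<j\le Nx}w(X_j)\Big].$$

*Then $|S_N(x)|\le C(1+|x|)$. If $\Phi_N(W_N)\to\Phi(B)$ in $L^2$, then*

$$\limsup_N\Big|S_N(x)-\frac{EX^2w(X)}{2\sigma^2}\,E[\Phi(B)Z_\delta(x)]\Big|\le C(1+|x|)\delta^{1/4}.$$

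*Proof.* Take $\sigma=1$ and $x>0$; negative $x$ is the same. Abbreviate $w_j=w(X_j)$, and similarly $w^\sharp_j,\tau_j$.

Let $\nu_i$ be the derivative of $\Phi_N$ in the height at $i/N$. Almost everywhere,

$$\sum_i|\nu_i|\le2,\qquad \frac{\partial\Phi_N}{\partial X_j}=N^{-1/2}\sum_{i\ge j}\nu_i .$$

Fubini's theorem gives $E[w(X)\Psi(X)]=E[w^\sharp(X)\Psi'(X)]$ for Lipschitz $\Psi$ and for $\Psi(x)=x^2/2$. In particular $Ew^\sharp=0$ and $EXw^\sharp=\frac12EX^2w$. It also gives

$$S_N(x)=N^{-1/2}E\sum_i\nu_i\sum_{0<j\le i\wedge Nx}w_j^\sharp ,$$

so Doob's inequality proves the first claim.

For $k<j$, integration by parts in $X_j$ and in $X_k$ gives

$$E\big[\Phi_N\,(w_j\tau_k-w_j^\sharp X_k)\big]=-N^{-1/2}E\Big[w_j^\sharp\tau_k\sum_{k\le i<j}\nu_i\Big].$$

Let $r=\lfloor\delta N\rfloor$. Average over $j-r\le k<j$ and sum over $0<j\le Nx$. On the right, the coefficient of each $\nu_i$ is bounded by

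$$\Big(\max_{-r\le i\le Nx}\frac1r\sum_{i-r<k\le i}\tau_k\Big)\Big(\max_{D}N^{-1/2}\Big|\sum_{j\in D}w_j^\sharp\Big|\Big),$$

where $D$ ranges over intervals in $(0,Nx]$ of length at most $r$.

The first factor has asymptotic $L^2$ norm at most $2$, by the law of large numbers on finitely many blocks of length $r$. For the second, use Donsker's theorem and the uniform integrability of squared maxima of normalized partial sums. Its $L^2$ norm converges to that of a Brownian modulus of continuity, which is at most $C(1+x)\delta^{1/4}$. Up to an error of this size, therefore,

$$S_N(x)=E\Big[\Phi_N\,\frac1r\sum_{j,k}w_j^\sharp X_k\Big]-E\Big[\Phi_N\,\frac1r\sum_{j,k}w_j(\tau_k-1)\Big].$$

For fixed $\delta$, both normalized double sums are bounded in $L^2$. Approximate their kernel in $L^2$ by step functions supported off the diagonal. The multivariate Donsker theorem then shows that they converge, jointly with $W_N$, to double Itô integrals against the Brownian limits of the partial sums of $X,w,w^\sharp,\tau-1$.

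Conditioning on $B$ replaces each of these Brownian motions by its linear regression on $B$. The first integral becomes $E[Xw^\sharp]Z_\delta(x)$. The second becomes $0$, because $EXw=0$. ∎

Call $\Phi\in\mathcal H_0$ *$K$-admissible* if it is an $L^2$ limit of elements of $\bigcup_M\mathrm{Lip}(M,K)$. Lemma 4 does not use (B), so we may apply it with $X$ standard Gaussian and $w(x)=x^2-1$. It shows that

$$|E\,\Phi(B)(Z_\delta(x)-Z_{\delta'}(x))|\le CK(1+|x|)\delta^{1/4}\qquad(\delta'<\delta)$$

for $\Phi\in\mathrm{Lip}(M,K)$, and hence for every $K$-admissible $\Phi$. We can thus define

$$q_x(\Phi)=\lim_{\delta\to0}E[\Phi(B)Z_\delta(x)].$$

Choosing $\delta=(\|\Phi\|/K)^{4/3}$ gives

$$|q_x(\Phi)|\le C(1+|x|)K^{2/3}\|\Phi\|^{1/3}. \tag{3}$$

Formally, $q_x(\Phi)$ is the pairing of $\Phi$ with the integral over $[0,x]$ of the Wick square of $B'$.

## 4. Uniqueness for the inviscid equation

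Let $\mathrm{Max}(M,K)\subset\mathrm{Lip}(M,K)$, $K\ge1$, consist of the functions

$$\varphi(h)=E\exp\Big(i\sum_l\beta_l\max_{x\in D}\big(h(x)+b_l(x)\big)\Big).$$

Here the sum is finite, $\sum|\beta_l|\le K$, and $D\subset[-M,M]$ is a finite set. The $b_l:D\to[-\infty,\infty)$ are random and not identically $-\infty$. Define $\mathrm{Min}(M,K)$ in the same way with minima, allowing the value $+\infty$ instead.

Let $\mathcal K(K)$ be the set of $f$ such that, for every integer $M\ge K$, some $f^M\in\mathrm{Lip}(M,K)$ satisfies $\|f-f^M\|\le Ke^{-M/K}$. Define $\mathcal K^{\max}(K)$ and $\mathcal K^{\min}(K)$ by requiring $f^M$ to lie in Max or Min. By Arzelà–Ascoli, $\mathcal K(K)$ is totally bounded in $\mathcal H_\theta$.

For $f\in\mathcal K(K)$ of charge $\theta$ and $\chi\in C_c^\infty$ with $\int\chi=-\theta$, put

$$\mathcal A(f,e_\chi)=-i\int\chi'(x)\,q_x(fe_\chi)\,dx .$$

Let $c_*=2^{-3/2}$. A *weak solution* is an $L^2$-continuous path $(f_s)_{0\le s\le t}$ in one set $\mathcal K(K)$ such that, for all these $\chi$,

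$$\langle f_s-f_r,e_\chi\rangle=c_*\int_r^s\mathcal A(f_u,e_\chi)\,du. \tag{4}$$

**Theorem 5.** *Let $f_s\in\mathcal K^{\min}(K)$ and $\varphi_s\in\mathcal K^{\max}(K)$ be weak solutions of charges $\theta$ and $-\theta$. Then $\langle f_t,\varphi_t\rangle=\langle f_0,\varphi_0\rangle$.*

*Proof.* Constants may depend on $K$ and $\theta$.

**Step 1. Two nearby Brownian motions.** Fix a smooth even probability density $\kappa_1$ supported in $[-1,1]$. For small $\ell$ put $\kappa=\ell^{-1}\kappa_1(\cdot/\ell)$, so that $1-\hat\kappa(k)^2\asymp\min(\ell^2k^2,1)$. Let $\zeta$ be a continuous stationary centred Gaussian process, independent of $B$, with spectral measure $(1-\hat\kappa^2)k^{-2}dk/2\pi$. Put

$$h=B,\qquad \tilde h=\kappa*h+\zeta .$$

If $\alpha+\beta$ has total mass zero, then

$$\operatorname{Var}\Big(\int h\,d\alpha+\int\tilde h\,d\beta\Big)=\int\frac{|\hat\alpha|^2+|\hat\beta|^2+2\hat\kappa\operatorname{Re}(\hat\alpha\overline{\hat\beta})}{2\pi k^2}\,dk .$$

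Thus $(h,\tilde h)$ is exchangeable modulo a common constant. In particular $\tilde h$ has Brownian increments, and $\tilde\zeta=h-\kappa*\tilde h$ is a copy of $\zeta$ independent of those increments.

The operator $\Gamma\varphi(h)=E_\zeta\varphi(\kappa*h+\zeta)$ is therefore a contraction, and $\langle f,\Gamma\varphi\rangle=\langle\Gamma f,\varphi\rangle$. It converges strongly to the identity as $\ell\to0$, as one checks on exponentials.

For compactly supported Lipschitz $g$, let $\zeta[g]$ be the element of the Gaussian space of $\zeta$ with $E\,\zeta[g]\zeta(y)=g(y)$ for all $y$. It exists, with

$$E\zeta[g]^2=\int\frac{|\hat g|^2k^2}{2\pi(1-\hat\kappa^2)}\,dk\le C\big(\ell^{-2}\|g\|_{L^2}^2+\|g'\|_{L^2}^2\big). \tag{5}$$

Define $\tilde\zeta[g]$ in the same way.

**Step 2. The commutator.** For $f,\varphi\in\mathrm{Lip}(M,K)$ of opposite charges, put

$$\Gamma_x\varphi(h)=E_\zeta\big[\varphi(\kappa*h+\zeta)\,\zeta[\kappa'(\cdot-x)]\big],\qquad \mathcal A_\ell(f,\varphi)=\int q_x(f\,\Gamma_x\varphi)\,dx .$$

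The function $\Gamma e_\beta$ is a constant multiple of $e_{\kappa*\beta}$, and $\Gamma_xe_\beta=-i(\kappa*\beta)'(x)\Gamma e_\beta$. Hence $\mathcal A_\ell(f,e_\beta)=\mathcal A(f,\Gamma e_\beta)$.

For $|x|>M+\ell$ we have $\Gamma_x\varphi=0$, since $\zeta[\kappa'(\cdot-x)]$ is then independent of $\zeta|_{[-M,M]}$. By (5), $f\Gamma_x\varphi$ is $C\ell^{-5/2}$-admissible and has norm at most $C\ell^{-5/2}\min(\|f\|,\|\varphi\|)$. So (3) gives

$$|\mathcal A_\ell(f,\varphi)|\le C\ell^{-5/2}M^2\min(\|f\|,\|\varphi\|)^{1/3}. \tag{6}$$

By telescoping, $\mathcal A_\ell(f,\varphi)=\lim_M\mathcal A_\ell(f^M,\varphi^M)$ exists for $f,\varphi\in\mathcal K(K)$, with

$$|\mathcal A_\ell(f,\varphi)-\mathcal A_\ell(f^M,\varphi^M)|\le C\ell^{-5/2}e^{-M/(4K)}. \tag{7}$$

By (6) and (7), this extension is independent of the approximants, bilinear, and uniformly $L^2$-continuous on $\mathcal K(K)^2$.

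Every element of $\mathrm{Lip}(M,K)$ is an $L^2$ limit of trigonometric polynomials in $\mathrm{Lip}(M,C)$, meaning linear combinations of $e_\beta$ with $\beta$ finitely supported. To see this, first replace $h$ by its linear interpolation on a fine grid. Then cut off the resulting Lipschitz function of the height differences, periodize it, and take Fejér means. For a function that already depends on finitely many heights, the gradients also converge, boundedly and in probability.

Consequently (4) extends to

$$\langle f_s-f_r,\Gamma\varphi\rangle=c_*\int_r^s\mathcal A_\ell(f_u,\varphi)\,du\qquad(\varphi\in\mathcal K(K)).$$

Apply this to both solutions on a partition of $[0,t]$ and let the mesh tend to zero. We obtain

$$\langle f_t,\Gamma\varphi_t\rangle-\langle f_0,\Gamma\varphi_0\rangle=c_*\int_0^t\mathcal F_\ell(f_s,\varphi_s)\,ds, \tag{8}$$

where $\mathcal F_\ell(f,\varphi)=\mathcal A_\ell(f,\varphi)+\mathcal A_\ell(\varphi,f)$.

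**Step 3. The commutator is local.** Let $Y$ have density $\kappa$, and put

$$g_{x,y}(z)=\operatorname{Cov}\big(1_{\{x+Y<y\}},1_{\{x+Y<z\}}\big),\qquad \Xi(x,y)=\tilde\zeta[g_{x,y}]+\zeta[g_{y,x}].$$

Note that $\Xi(x,y)=0$ unless $|x-y|<\ell$. Let $f,\varphi\in\mathrm{Lip}(M,K)$ depend on finitely many heights, and write $\partial_x$ for the derivative in the height at $x$. We claim that

$$\mathcal F_\ell(f,\varphi)=E\sum_{x,y}\partial_yf(h)\,\partial_x\varphi(\tilde h)\,\Xi(x,y). \tag{9}$$

By Step 2 it suffices to take $f=e_\alpha$ and $\varphi=e_\beta$. Put $a(x)=\alpha((x,\infty))$, $b(x)=\beta((x,\infty))$ and $e=E\,e_\alpha(h)e_\beta(\tilde h)$.

For $\Phi=\exp(i\int A\,dB)$, Gaussian integration by parts gives $q_x(\Phi)=-E[\Phi]\int_0^xA^2$. Therefore

$$\mathcal F_\ell(e_\alpha,e_\beta)=-ie\Big\{\int(\kappa*\beta)(a+\kappa*b)^2+\int(\kappa*\alpha)(b+\kappa*a)^2\Big\}.$$

Expand the squares. The terms $\int(\kappa*\beta)(\kappa*b)^2=-\theta^3/3$ and $\int(\kappa*\alpha)(\kappa*a)^2=\theta^3/3$ cancel. Integration by parts turns the two cross terms into

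$$\theta^3-\int(\kappa*b)^2d\alpha\qquad\text{and}\qquad-\theta^3-\int(\kappa*a)^2d\beta .$$

So the expression in braces equals

$$\int\big[\kappa*(a^2)-(\kappa*a)^2\big]d\beta+\int\big[\kappa*(b^2)-(\kappa*b)^2\big]d\alpha .$$

The integrands are $\operatorname{Var}a(x+Y)$ and $\operatorname{Var}b(y+Y)$. Hence this is

$$\iint\Big(\int g_{x,y}\,d\alpha+\int g_{y,x}\,d\beta\Big)\alpha(dy)\beta(dx).$$

On the other hand, the independence statements in Step 1 give

$$E\big[e_\alpha(h)e_\beta(\tilde h)\Xi(x,y)\big]=ie\Big(\int g_{x,y}\,d\alpha+\int g_{y,x}\,d\beta\Big).$$

Since $\partial_ye_\alpha=i\alpha(\{y\})e_\alpha$, and likewise for $e_\beta$, this proves (9).

**Step 4. An argmax is rarely near an argmin.** Put $M=\lceil\log^2\ell\rceil$ and $\varphi^z(h)=\varphi(h(\cdot+z))$. We claim that, for $f\in\mathrm{Min}(M,K)$ and $\varphi\in\mathrm{Max}(M,K)$,

$$\int_0^1|\mathcal F_\ell(f,\varphi^z)|\,dz\le C\ell^{1/4}. \tag{10}$$

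By (9) it suffices to bound $\int_0^1E|\Xi(x^z,y_*)|\,dz$, where

$$y_*=\arg\min(h+a),\qquad x^z=\arg\max(\tilde h+b^z),\qquad b^z=b(\cdot-z).$$

Now $a$ and $b$ denote random functions from the definitions of $f$ and $\varphi$. They are independent of each other and of $(h,\tilde h)$. Ties have probability zero.

Let $\epsilon=1/16$ and $\eta=\ell^{1/2-\epsilon}$. Let $G$ be the event that, for all $x,y\in[-M-2,M+2]$ with $|x-y|\le3\ell$,

$$|h(x)-\tilde h(x)|\le\eta,\qquad|h(x)-h(y)|\le\eta,\qquad|\Xi(x,y)|\le\ell^{-1/2-\epsilon}.$$

Rescale space by $\ell$ and divide these three Gaussian fields by $\ell^{1/2}$, $\ell^{1/2}$ and $\ell^{-1/2}$. Their laws are then independent of $\ell$ and invariant under joint translation of $x,y$. They are also Hölder in mean square. For $\Xi$ this follows from (5) and $g'_{x,y}(z)=\kappa(z-x)\big(1_{\{z<y\}}-P(x+Y<y)\big)$. Their suprema on unit boxes thus have Gaussian tails. A union bound shows that $P(G^c)$, and the contribution of $G^c$ to $E|\Xi(x^z,y_*)|$, are smaller than any power of $\ell$.

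Cover $[-M,M]$ by disjoint intervals $S$ of length $\ell$. Let $S^*$ be the $\ell$-neighbourhood of $S$, and let $\pi(x)$ be the point of $\bar S$ nearest to $x$. Put $h^S(x)=h(x)-h(\pi(x))$ and

$$A_S^z=\Big\{\max(h^S+b^z)\le\max_{S^*}b^z+3\eta\Big\}.$$

On $G$, the condition $x^z\in S^*$ implies $A_S^z$.

Condition on $a$, $b$ and the increments of $h$ inside $S$. The values of $h^S$ are increasing functions of independent increments, read outwards from $S$. Only finitely many of these increments matter. The event $A_S^z$ is decreasing in them, while $\{y_*\in S\}$ is increasing. Moreover, the conditional probability of $A_S^z$ depends only on $b$, and that of $\{y_*\in S\}$ does not depend on $b$. Harris's inequality therefore gives

$$P\big(G,\ |x^z-y_*|<\ell\big)\le\sum_SP(y_*\in S)\,P(A_S^z). \tag{11}$$

On $G\cap A_S^z$ we have $\max(h+b^z)\le\max_{S^*}(h+b^z)+4\eta$. Choose a function $g$ that equals $5\eta$ on $S^*$, vanishes outside an interval $S^{**}$ of length $5\eta^2$, and has $\int (g')^2\le50$. On that event, $\arg\max(h+g+b^z)\in S^{**}$. By the Cameron–Martin theorem and Hölder's inequality,

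$$P(G\cap A_S^z)\le C\,P\big(\arg\max(h+b^z)\in S^{**}\big)^{1-\epsilon}.$$

The last argmax has the law of $z+\arg\max(h+b)$. So the probability on the right integrates over $z$ to at most $5\eta^2$. Jensen's inequality gives $\int_0^1P(A_S^z)\,dz\le C\eta^{2-2\epsilon}$ for every $S$.

Since $\sum_SP(y_*\in S)=1$, (11) yields

$$\int_0^1E|\Xi(x^z,y_*)|\,dz\le C\ell^{-1/2-\epsilon}\eta^{2-2\epsilon}\le C\ell^{1/2-4\epsilon}=C\ell^{1/4}.$$

**Step 5. Conclusion.** The definition of a weak solution is translation invariant. So the paths $(\varphi^z_s)$, $z\in[0,1]$, are weak solutions, and they lie in a common set $\mathcal K(K')$. Combining (7), (8) and (10),

$$\int_0^1\big|\langle f_t,\Gamma\varphi_t^z\rangle-\langle f_0,\Gamma\varphi_0^z\rangle\big|\,dz\le Ct\big(\ell^{1/4}+\ell^{-5/2}e^{-(\log\ell)^2/C}\big).$$

Letting $\ell\to0$ gives $\langle f_t,\varphi_t^z\rangle=\langle f_0,\varphi_0^z\rangle$ for almost every $z\in[0,1]$. Both sides are continuous in $z$, so equality holds at $z=0$. ∎

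## 5. The stationary scaling limit

Let $h_0$ be stationary, and put $H_k(x)=h_k(pk+Nx)/(\sigma\sqrt N)$, with linear interpolation. Fix $t>0$ and integers $n=Tt+O(1)$. Fix finitely supported measures $\alpha,\beta$ of masses $\theta,-\theta$. Moving their atoms by $O(1/N)$ affects nothing below, so all roundings are immaterial.

Let $\varphi_k^N(h)$ be the expectation of $e_\beta(H_n)$ when the evolution starts at time $k$ from the scaled profile $h$. Let $f_k^N(h)$ be the expectation of $e_\alpha(H_0)$ when the reversed evolution of Lemma 1(b) starts at time $k$ from $h$. By sup-norm contraction, both lie in $\bigcup_M\mathrm{Lip}(M,K)$ for a fixed $K$.

Modulo constants, $H_k$ has the law of a translate $W_{N,k}$ of $W_N$ by less than $1/N$. We write $f_k^N\to f$ if $f_k^N(W_{N,k})\to f(B)$ in $L^2$.

**Proposition 6.** *Every sequence $N\to\infty$ has a subsequence along which $f^N_{\lfloor ns/t\rfloor}\to f_s$ and $\varphi^N_{\lfloor ns/t\rfloor}\to\varphi_s$ for all $s\in[0,t]$. The limits are weak solutions in $\mathcal K^{\min}(K)$ and $\mathcal K^{\max}(K)$ respectively, for some $K$.*

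*Proof. Compactness.* Define $\varphi_k^{N,M}$ by replacing the $\oplus$-sum over starting points by the maximum over starting points in $[-M,M]$. For large $M$ it belongs to $\mathrm{Max}(M,K)$. Replacing $\oplus$ by a maximum costs $O(N^{-1/2}\log N)$. Hence, for bounded continuous $g$ and $M\ge M_0(g)$, the gap between the two bounds of Lemma 2 gives

$$\big\|\varphi_k^N(H_k+g)-\varphi_k^{N,M}(H_k+g)\big\|_{L^2}\le Ce^{-M/C}+o(1), \tag{12}$$

uniformly in $k$. By the minus sign in Lemma 1(b), the same holds for $f_k^N$ with approximants in $\mathrm{Min}(M,K)$.

In these uniformly Lipschitz approximants we may replace $W_{N,k}$ by $B$. Total boundedness then shows that every sequence $f^N_{k_N}$ has a subsequence converging to an element of $\mathcal K^{\min}(K)$, after enlarging $K$. The same holds for $\varphi$ with $\mathcal K^{\max}(K)$.

*The equation.* Fix $\chi\in C_c^\infty$ with $\int\chi=-\theta$. Then

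$$\int H_k\chi=\frac1{\sigma\sqrt N}\sum_jd_j^kh_k(j),\qquad d_j^k=\frac1N\chi_N\Big(\frac{j-pk}N\Big),$$

where $\chi_N$ is $\chi$ convolved with the tent density on $[-1/N,1/N]$. Taylor's formula gives

$$d_j^k=(1-p)d_j^{k+1}+p\,d_{j+1}^{k+1}+O(N^{-3}).$$

The errors sum to zero and occupy an interval of $O(N)$ sites. Let $I_j,J_j$ be as in Lemma 1, now for the step from $k$ to $k+1$. Then

$$\Delta:=\int(H_{k+1}-H_k)\chi=\frac1{\sigma\sqrt N}\sum_jd_j^{k+1}\big(pI_j+(1-p)J_j\big)+O_{L^2}(N^{-2}).$$

In particular $E\Delta^2=O(N^{-2})$.

Put $w(X)=E[pI+(1-p)J\mid X]$. Independence of $I$ and $J$ gives

$$Ew=0,\qquad EXw=p\operatorname{Var}I-(1-p)\operatorname{Var}J=0,\qquad EX^2w=\gamma .$$

Also $w(x)=E[U\oplus(V+x)]-(1-p)x$ is 1-Lipschitz. So $x\pm w(x)$ are increasing, which implies $|w^\sharp|\le\tau$. Thus Lemma 4 applies to $w$.

Let $X_j$ denote the increments of $h_k$. The Markov property gives

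$$E\,e_\alpha(H_0)\big(e_\chi(H_{k+1})-e_\chi(H_k)\big)=\frac i{\sigma N^{3/2}}E\Big[(f_k^Ne_\chi)(H_k)\sum_jNd_j^{k+1}w(X_j)\Big]+O(N^{-2}). \tag{13}$$

Sum by parts and apply Lemma 4. The right side is $O(1/T)$, uniformly in $k$. If $f_k^N\to f$, then $T$ times the right side converges to

$$\frac{T\gamma}{2\sigma^3N^{3/2}}\,\mathcal A(f,e_\chi)=c_*\mathcal A(f,e_\chi).$$

By the $O(1/T)$ bound, we can choose a subsequence along which $E\,e_\alpha(H_0)e_\chi(H_{\lfloor ns/t\rfloor})$ converges to a Lipschitz function of $s$, for a countable family of $e_\chi$ with dense span. These limits determine every subsequential limit of $f^N_{\lfloor ns/t\rfloor}$. So convergence holds for every $s$. The path $f_s$ is weakly continuous in a totally bounded set, hence continuous. Summing (13) and using bounded convergence gives (4).

For $\varphi$, take $\int\chi=\theta$ and use $d_j^{k+1}=(1-p)d_j^k+p\,d_{j-1}^k+O(N^{-3})$. This gives

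$$\Delta=\frac1{\sigma\sqrt N}\sum_jd_j^k\big(pI_{j+1}+(1-p)J_j\big)+O_{L^2}(N^{-2}).$$

Write $e_\chi(H_{k+1})-e_\chi(H_k)=e_\chi(H_{k+1})(i\Delta+O(\Delta^2))$, and condition on the increments $I_{j+1}-J_j$ of $h_{k+1}$. We obtain the analogue of (13) for $e_\beta(H_n)$ and $\varphi^N_{k+1}$, with the same $w$ and the same sign. The rest is identical. ∎

Put $\mathcal L_*=\mathcal L/\sqrt2$ and $\mathfrak h_th(y)=\sup_x\big(h(x)+\mathcal L_*(x,0;y,t)\big)$, with $\mathcal L$ independent of $B$.

**Proposition 7.** *Let $g$ be continuous, piecewise linear and compactly supported. Let $H_n^g$ be the scaled profile at time $n$ started from $W_N+g$. For any $y_1,\dots,y_m$,*

$$\big(W_N,(H_n^g(y_j))_j\big)\Longrightarrow\big(B,(\mathfrak h_t(B+g)(y_j))_j\big).$$

*Proof.* Let $\beta$ be supported on the $y_j$, and put $\psi(h)=E\,e_\beta(\mathfrak h_th)$. Take subsequential limits $f_s,\varphi_s$ for our model, and $\varphi_s^{\exp}$ for exponential LPP. By (I1), (I2) and (12), $\varphi_0^{\exp}=\psi$. Also $f_0=e_\alpha$ and $\varphi_t^{\exp}=e_\beta$. Theorem 5, applied to $f$ and $\varphi^{\exp}$, gives

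$$\langle e_\alpha,\varphi_0\rangle=\lim E\,e_\alpha(H_0)e_\beta(H_n)=\langle f_t,e_\beta\rangle=\langle e_\alpha,\psi\rangle .$$

Since $\alpha$ is arbitrary, $\varphi_0^N\to\psi$.

Pass to a subsequence along which, for every large integer $M$, the uniformly Lipschitz functions $\varphi_0^{N,M}$ converge pointwise to some $\psi^M$. By (12) with $g=0$, $\psi^M(B)\to\psi(B)$ in probability. By the Cameron–Martin theorem, $\psi^M(B+g)\to\psi(B+g)$ in probability. Applying (12) again gives $\varphi_0^N(W_N+g)\to\psi(B+g)$ in probability. These are the conditional characteristic functions given the initial data, so the proposition follows. ∎

## 6. Proof of Theorem A

Let $\mathcal L_N$ be the field in Theorem A divided by $\sqrt2$. Fix $s<t$, finitely many distinct points $x_i$, finitely many points $y_j$, and real numbers $a_i,b_j$. Put

$$Y_N=\max_{i,j}\big(a_i+\mathcal L_N(x_i,s;y_j,t)+b_j\big),$$

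and define $Y$ in the same way from $\mathcal L_*$. We first prove that $Y_N\Rightarrow Y$. By translation invariance we may take $s=0$.

Define $Y_N^\epsilon$ by also maximizing over starting points within $\epsilon$ of each $x_i$. Fix $\eta>0$ and condition on the event that $|W_N(x_i)|<\eta$ for all $i$. This event is independent of the weights. Its Brownian counterpart has positive probability and null boundary.

Let $g$ be a sum of disjoint tents of half-width $\epsilon$ and heights $K+a_i>0$, centred at the $x_i$. Put $Q_N=\max_j(b_j+H_n^g(y_j))-K$. By Proposition 7, $Q_N$ has a conditional limit in law. By (I1), as $\epsilon\to0$ and then $K\to\infty$, that limit tends to

$$\max_{i,j}\big(a_i+B(x_i)+\mathcal L_*(x_i,0;y_j,t)+b_j\big),$$

which is within $\eta$ of $Y$. With probability tending to one as $N\to\infty$ and then $\epsilon\to0$,

$$Y_N-2\eta\le Q_N\le\max\Big(Y_N^\epsilon+2\eta,\ \max_j\big(b_j+H_n^0(y_j)\big)-K+1\Big).$$

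The variables $H_n^0(y_j)$ are tight, and $Y_N^\epsilon$ increases with $\epsilon$. Letting $\eta\to0$ last, we get, for every real $r$ and every fixed $\epsilon>0$,

$$\limsup_NP(Y_N>r)\le P(Y\ge r),\qquad\liminf_NP(Y_N^\epsilon>r)\ge P(Y>r). \tag{14}$$

Apply the second inequality on the time interval $[\delta,t]$, with $\epsilon$ a small constant times $\delta^{2/3}$. Call the resulting maximum $Y_N^{\epsilon,\delta}$. Its maximizing index $i$ and starting point are independent of the weights before time $\delta$. By Lemma 3 and superadditivity,

$$\limsup_NP\big(Y_N<Y_N^{\epsilon,\delta}-A\delta^{1/3}\big)\to0\quad\text{as }A\to\infty,$$

uniformly in $\delta$. Let $\delta\to0$, using the continuity of $\mathcal L$, and then let $A\to\infty$. This gives $\liminf_NP(Y_N>r)\ge P(Y>r)$. With (14), $Y_N\Rightarrow Y$.

In particular each value of $\mathcal L_N$ is tight. Let $\mathcal M$ be a subsequential limit of $\sqrt2\mathcal L_N$ on rational points. For $f\in\mathrm{NW}$ and rational $y$, put

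$$K_{s,t}f(y)=\max_x\big(f(x)+\mathcal M(x,s;y,t)\big),\qquad K_{s,s}f=f .$$

Varying the $b_j$ shows that $K_{s,t}f$ has the finite-dimensional distributions required in (I3). For $s<t$ it therefore extends continuously to real $y$. Independence passes to the limit, and commutation with constants is clear. The monotonicity condition follows from superadditivity of $L$. By (I3), $\mathcal M$ is the restriction of a directed landscape $\mathcal L$.

It remains to treat real space-time points $u,v$. Let $\xi$ be a subsequential limit of $\sqrt2\mathcal L_N(u;v)$, taken jointly with $\mathcal M$. Choose rational points $u'\to u$ and $v'\to v$ at intermediate times, with spatial displacements no larger than the time displacements. Then

$$\mathcal L_N(u;v)\ge\mathcal L_N(u;u')+\mathcal L_N(u';v')+\mathcal L_N(v';v).$$

The one-point limits of the two outer terms tend to $0$ in probability by (I1). Hence $\xi\ge\mathcal L(u;v)$ almost surely. The two sides have the same law, so they are equal. ∎

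## 7. Proof of Theorem B

The construction was suggested by Comets' observation that LPP with Gumbel edge weights is a log-gamma polymer in disguise [C]. The case $\omega=1$ below is of that kind. For nonconstant $\omega$, the stationary increments are no longer of beta–gamma type.

### Reduction to a positivity problem

For $\lambda\in(0,\mu)$, let $A_1$ have density proportional to $a^{\lambda-1}e^{-a}\omega(a)$. Let $A_2$ be an independent Gamma$(\mu-\lambda)$ variable. Put $I=-\vartheta\log A_1$, $J=-\vartheta\log A_2$ and $X=I-J$.

For $a,b>0$ write $R=a+b$ and $s=a/R$. Then

$$P\big(I\le-\vartheta\log a\mid X=\vartheta\log(b/a)\big)=F_\omega(a,b):=\frac{\int_R^\infty r^{\mu-1}e^{-r}\omega(sr)\,dr}{\int_0^\infty r^{\mu-1}e^{-r}\omega(sr)\,dr}.$$

This does not depend on $\lambda$. Suppose we find $(U,V)$ with

$$P\big((U+\vartheta\log a)\oplus(V+\vartheta\log b)\le0\big)=F_\omega(a,b)\quad\text{for all }a,b>0. \tag{15}$$

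Taking it independent of $X$, we get that $(X,U\oplus(V+X))$ has the law of $(X,I)$. So (B) holds for every $\lambda$. Letting $b\to0$ in (15) gives the stated marginal law of $U$.

We seek a density for $(e^{-U/\vartheta},e^{-V/\vartheta})$. Write $F_1(R)$ for $F_\omega$ when $\omega=1$, and put $Z(s)=\Gamma(\mu)^{-1}\int_0^\infty r^{\mu-1}e^{-r}\omega(sr)\,dr$.

### Last passage percolation

Here (15) says that $F_\omega$ is a joint survival function. It is continuous on the closed quadrant, equals $1$ at the origin, and tends to $0$ at infinity. So it suffices to show $\partial_a\partial_bF_\omega\ge0$. We have

$$\partial_a\partial_bF_1=R^{\mu-2}(1-\mu+R)e^{-R}/\Gamma(\mu).$$

The difference $F_\omega-F_1$ is

$$G(s,R)=\frac1{\Gamma(\mu)}\int_R^\infty r^{\mu-1}e^{-r}\Big(\frac{\omega(sr)}{Z(s)}-1\Big)dr .$$

For $k\le2$, the $k$-th $s$-derivative of the bracket is $O(\varepsilon(1+r)^k)$. Its $r$-derivative is $O(\varepsilon)$. Using $G(s,0)=0$ for small $R$, we get $|G_s|+|G_{ss}|\le C\varepsilon R^\mu(1+R)e^{-R}$.

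Since $\partial_a=\partial_R+(1-s)R^{-1}\partial_s$ and $\partial_b=\partial_R-sR^{-1}\partial_s$,

$$|\partial_a\partial_bG|\le C\Big(|G_{RR}|+\frac{|G_{Rs}|}R+\frac{|G_s|+|G_{ss}|}{R^2}\Big)\le C\varepsilon R^{\mu-2}(1+R)e^{-R}.$$

For small $\varepsilon$ this is at most $\frac12\partial_a\partial_bF_1$.

### Polymers

Here (15) asks for a density $\pi$ on $(0,\infty)^2$ with $\mathcal T\pi=F_\omega$, where

$$\mathcal T\pi(a,b)=\iint\pi(y,z)\,1_{\{a^2/y^2+b^2/z^2\le1\}}\,dy\,dz .$$

Let $\mathsf E$ be standard exponential and $\xi_1,\xi_2$ standard normal, all independent. The vector $\sqrt{2\mathsf E}\,(|\xi_1|/c_1,|\xi_2|/c_2)$ has density

$$\pi_{c_1,c_2}(y,z)=C_0\,c_1c_2\int_0^\infty t^{-1}\exp\Big(-t-\frac{c_1^2y^2+c_2^2z^2}{4t}\Big)dt,$$

with $C_0$ an absolute constant. The variable $\xi_1^{-2}$ is $\frac12$-stable, with $Ee^{-r^2/(2\xi_1^2)}=e^{-r}$. It follows that $\mathcal T\pi_{c_1,c_2}=e^{-c_1a-c_2b}$. Differentiation in $R$ verifies that

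$$F_1(R)=\int_1^\infty e^{-cR}\nu(dc),\qquad\nu(dc)=\frac{(c-1)^{-\mu}\,dc}{c\,\Gamma(\mu)\Gamma(1-\mu)}.$$

So $\pi^0=\int\pi_{c,c}\,\nu(dc)$ solves the problem for $\omega=1$.

For general $\omega$ we have $Z(s)=1+\int(1+\eta s)^{-\mu}m(d\eta)$, and

$$F_\omega-F_1=\int m(d\eta)\sum_{k\ge0}d_k(\eta)\,s^k\big[F_1(R+\eta a)-F_1(R)\big], \tag{16}$$

where $\sum_kd_k(\eta)s^k=(1+\eta s)^{-\mu}/Z(s)$. This function is analytic and uniformly bounded on $|s|\le4$, so $|d_k|\le C4^{-k}$.

For $k=0$, the bracket in (16) is $\mathcal T$ applied to $\int(\pi_{c+c\eta,c}-\pi_{c,c})\,\nu(dc)$, which is bounded in absolute value by $2\pi^0$. For $k\ge1$, use $s^k=a^k\int_0^\infty e^{-uR}u^{k-1}du/(k-1)!$. It shows that $s^k$ times the bracket equals $\mathcal T\pi^{(k)}$, where

$$\pi^{(k)}=\int\nu(dc)\int_c^\infty\frac{(v-c)^{k-1}}{(k-1)!}\,(-\partial_{c_1})^k\big[\pi_{v+c\eta,v}-\pi_{v,v}\big]\,dv .$$

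Put $\bar v=(v+1)/2$. For complex $c_1$ within $(v-1)/3$ of $[v,2v]$,

$$\operatorname{Re}c_1^2\ge v^2-2v(v-1)/3\ge\bar v^2 ,$$

and hence $|\pi_{c_1,v}|\le10\,\pi_{\bar v,\bar v}$. Cauchy's estimates now give

$$\big|\partial_{c_1}^k[\pi_{v+c\eta,v}-\pi_{v,v}]\big|\le C\,(k+1)!\,3^k(v-1)^{-k}\,\frac cv\,\pi_{\bar v,\bar v}.$$

For $v\ge2$ this uses the derivative of order $k+1$. For $v<2$ it uses $c/v\ge\frac12$.

Since $v-c\le v-1$ and $\int_1^vc\,\nu(dc)=C(v-1)^{1-\mu}$,

$$|\pi^{(k)}|\le Ck^23^k\int_1^\infty(v-1)^{-\mu}v^{-1}\pi_{\bar v,\bar v}\,dv\le Ck^23^k\pi^0 .$$

Summing (16) gives $F_\omega=\mathcal T\pi$ with $|\pi-\pi^0|\le C\varepsilon\pi^0$. For small $\varepsilon$, $\pi$ is positive. Its mass is $F_\omega(0,0)=1$.

### Regularity and directions

In both constructions the density is at most twice the one for $\omega=1$, whose marginals are Gamma$(\mu)$. So $U,V$ are integrable, and the rest of (R1) is clear. The density of $X$ is comparable to a two-sided exponential. Its Stein kernel is therefore $O(1+|x|)$, which gives (R2).

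The cumulants of $\log A_1$ are the derivatives at $\lambda$ of $\log\Gamma+\log\Omega$, where

$$\Omega(z)=\Gamma(z)^{-1}\int_0^\infty a^{z-1}e^{-a}\omega(a)\,da .$$

On the disc $|z-\lambda|\le\lambda/2$ we have $|\Omega-1|\le\varepsilon\,\Gamma(\operatorname{Re}z)/|\Gamma(z)|\le C\varepsilon$, uniformly in $\lambda$. So the $k$-th derivative of $\log\Omega$ at $\lambda$ is $O(\varepsilon\lambda^{-k})$.

Let $\psi_1=(\log\Gamma)''$. Since $\psi_1(\lambda)\ge\lambda^{-2}$ and $-\psi_1'(\lambda)\ge2\lambda^{-3}$, both $I$ and $J$ have positive third cumulant for small $\varepsilon$. This gives (R3) for every $\lambda$. Also $\operatorname{Var}I\to\infty$ as $\lambda\to0$, and $\operatorname{Var}J\to\infty$ as $\lambda\to\mu$. So $p$ takes every value in $(0,1)$.

### The four beta–gamma models

Property (B) is recorded in [CN1], and (R1) is clear. By the beta–gamma algebra, $e^X$ is a gamma variable, a beta variable, or a ratio of independent gamma variables. In each case the Stein kernel of $X$ is $O(1+|x|)$, so (R2) holds.

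In the parametrization of [CN1], tilting shifts $\lambda$. So (R3) says that $\operatorname{Var}I/\operatorname{Var}J$ has positive $\lambda$-derivative. The variances are:

| Model | $\operatorname{Var}I$ | $\operatorname{Var}J$ |
|---|---|---|
| log-gamma | $\psi_1(\mu-\lambda)$ | $\psi_1(\lambda)$ |
| strict-weak | $\psi_1(\lambda+\mu)$ | $\psi_1(\lambda)-\psi_1(\lambda+\mu)$ |
| beta | $\psi_1(\lambda+\mu)-\psi_1(\lambda+\mu+\beta)$ | $\psi_1(\lambda)-\psi_1(\lambda+\mu)$ |
| inverse-beta | $\psi_1(\mu-\lambda)-\psi_1(\mu-\lambda+\beta)$ | $\psi_1(\lambda)+\psi_1(\mu-\lambda+\beta)$ |

The first case is immediate. For the next two, use $\psi_1(z)=\int_0^\infty te^{-zt}(1-e^{-t})^{-1}dt$. The ratio is the mean of a strictly decreasing function of $t$, namely $1/(e^{\mu t}-1)$ or $(1-e^{-\beta t})/(e^{\mu t}-1)$, under a measure tilted by $e^{-\lambda t}$. Its derivative is therefore positive.

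In the last case, divide both variances by $\psi_1(\mu-\lambda+\beta)$. The numerator then has positive derivative by strict log-convexity of $\psi_1$, and the denominator decreases. ∎
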